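\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathcal{F}}
\newcommand{\FF}{\mathfrak{F}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\dr}{\mathrm{dr}}
\newcommand{\eff}{\mathrm{eff}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Entanglement growth in the $q$-boson chain]
{The quasiparticle formula for entanglement growth in the $q$-boson chain}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove the formula of Alba and Calabrese for the entanglement entropy after a quench
of the interacting $q$-boson chain from a coherent product state, at every repulsive coupling
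and every density. The proof uses triangular operators that intertwine the chain with free fermions.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

An interacting quantum chain that starts from a product state usually becomes entangled as it evolves.
Calabrese and Cardy \cite{CC} attributed this to pairs of quasiparticles that are emitted with
opposite momenta and travel ballistically. For interacting models solvable by the Bethe Ansatz,
Alba and Calabrese \cite{AC1,AC2} turned this picture into a precise conjecture. It states that the von Neumann
entropy of an interval of length $\ell$ at time $T$ behaves as
\begin{equation}\label{AC}
\int \min\bigl(2|v^{\eff}(\xi)|\,T,\ \ell\bigr)\, s(\xi)\,\mathrm{d}\xi
\end{equation}
when $\ell$ and $T$ are large and comparable. Here $s$ is the Yang--Yang entropy density of the
generalized Gibbs ensemble selected by the initial state, and $v^{\eff}$ is the dressed velocity in that ensemble.
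The formula has been derived for the free-fermionic XY chain \cite{FC}. Exact results for interacting systems
concern special circuits in discrete time, notably dual-unitary circuits \cite{PBCP} and the Rule 54
automaton \cite{KB}. For interacting Hamiltonians the evidence consists of numerical simulations \cite{AC1,AC2}
and of a non-rigorous space-time duality argument \cite{BKALC}. We know of no proof for such a Hamiltonian.

Below we prove Eq. \eqref{AC}, for all ratios $\ell/T$, for the $q$-boson chain \cite{BIK}.
This is an integrable discretization of the repulsive delta Bose gas that is diagonalized by the Hall--Littlewood
polynomials \cite{D,Ts}. The initial state is a product of coherent states, the lattice analog of the
condensate whose quench was studied in \cite{DWBC}. (See \cite{Po} for other quenches of the chain.)

Van Diejen and Emsiz \cite{DE} trade the Hall--Littlewood Laplacian
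in rank one for the free Laplacian by an explicit intertwining operator that is not unitary but triangular.
We use a family of intertwiners of this kind for arbitrarily many particles. By triangularity they send
the two sides of a spatial cut to exactly orthogonal sets of fermionic modes. A Gaussian
(Hubbard--Stratonovich) integral over the family then recovers the unitary Hall--Littlewood transform, with a
total weight that is only quasi-polynomial in the particle number. This controls the sum over permutations in the Bethe wave function,
which was singled out in \cite{DH} as the obstacle to an analysis at large scales.

The paper has the following plan. Section \ref{sec2} states the result and recalls the Hall--Littlewood transform.
Section \ref{sec3} introduces the intertwiners and decomposes the transform across a cut.
In Section \ref{sec4} the initial state is written as a superposition of quasi-free states, whose entanglement
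is computed in Section \ref{sec5}. These ingredients are combined in Section \ref{sec6}.

The position of the fermionic cut will be determined by a fixed-point equation. This equation is known from generalized hydrodynamics, where it
expresses the change of metric of Doyon, Spohn and Yoshimura \cite{DSY} and was analyzed by H\"ubner and Doyon \cite{HD}.
Here it is derived from the microscopic dynamics, and no hydrodynamic assumption is made.

\section{The $q$-boson chain}\label{sec2}

\subsection{Quench from a coherent state}
Fix $t\in(0,1)$ and let $[n]:=(1-t^n)/(1-t)$. Each site $x\in\mathbb{Z}$ carries an orthonormal basis
$|n\rangle$, $n\geq 0$, and the bounded operator $\beta_x|n\rangle=\sqrt{[n]}\,|n-1\rangle$. The Hamiltonian is
\begin{equation}
H=\sum_{x\in\mathbb{Z}}(\beta_{x+1}^*\beta_x+\beta_x^*\beta_{x+1}).
\end{equation}
For $0\leq\zeta<(1-t)^{-1/2}$, let $|\zeta\rangle$ be the unit vector proportional to
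$\sum_n\zeta^n([n]!)^{-1/2}|n\rangle$. Its mean occupation takes all nonnegative values.
We write $S(\ell,T)$ for the von Neumann entropy of $\ell$ consecutive sites at time $T$, when the infinite
chain starts from $\bigotimes_x|\zeta\rangle$.

Functions on the unit circle are written in terms of $z=e^{i\xi}$. The integral $\int$ and the convolution $*$
refer to the measure $\mathrm{d}\xi/2\pi$. Let
\begin{equation*}
\varphi:=\sum_{m\in\mathbb{Z}}t^{|m|}z^m>0,\qquad v:=2\sin\xi,\qquad
w_0:=\frac{\zeta^4(1-t)^2\cot^2(\xi/2)}{|1-tz^2|^2},
\end{equation*}
and consider the thermodynamic Bethe Ansatz equation
\begin{equation}\label{TBA}
w=w_0\exp\bigl(\varphi*\log(1+w)\bigr).
\end{equation}
Given $w$ with $\log(w/w_0)$ bounded, put $\vartheta:=w/(1+w)$. Since $\vartheta<1$ almost everywhere and $\int\varphi=1$,
\begin{equation}\label{contr}
\max\,(\varphi*\vartheta)<1.
\end{equation}
Hence $f^{\dr}=f+\varphi*(\vartheta f^{\dr})$ has a unique bounded solution for bounded $f$, and $1^{\dr}\geq 1$.
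Let $v^{\eff}:=v^{\dr}/1^{\dr}$ and $\eta(u):=-u\log u-(1-u)\log(1-u)$.

\begin{theorem}\label{main:thm}
Let $0<t<1$ and $0<\zeta<(1-t)^{-1/2}$.
\begin{itemize}
\item[(i)] Eq. \eqref{TBA} has exactly one solution with $\log(w/w_0)$ bounded.
\item[(ii)] If $T\to\infty$ and $\ell/T\to\alpha\in(0,\infty)$, then
\begin{equation}\label{limit}
\frac{S(\ell,T)}{T}\longrightarrow\mathcal{S}:=\int\min\bigl(2|v^{\eff}|,\alpha\bigr)\,1^{\dr}\,\eta(\vartheta).
\end{equation}
\end{itemize}
\end{theorem}

This is Eq. \eqref{AC} with $s=1^{\dr}\eta(\vartheta)/2\pi$ (cf. Remark \ref{GGE:rem}). The proof is given in Section \ref{sec6}.
Throughout, $C$ and $c$ denote positive constants. They may depend on $t,\zeta,\alpha$ and on any
tolerance or index that is declared fixed.

\subsection{Hall--Littlewood transform}
Let $\F$ be the Hilbert space spanned by the configurations $|\lambda\rangle$ of finitely many particles at positions
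$\lambda_1\geq\cdots\geq\lambda_N$, with occupation numbers $n_x$. We write $\F_I$ for the subspace with all particles in
$I\subset\mathbb{Z}$, and a superscript fixes the particle number. We identify
\begin{equation*}
|\lambda\rangle=\Bigl(\prod_x[n_x]!\Bigr)^{1/2}P_\lambda
=\Bigl(\prod_x[n_x]!\Bigr)^{-1/2}\sum_{\pi\in S_N}\pi\Bigl(z^\lambda\prod_{i<j}\frac{z_i-tz_j}{z_i-z_j}\Bigr),
\end{equation*}
where $P_\lambda(z_1,\ldots,z_N;t)$ is the Hall--Littlewood polynomial.

Let $\FF$ be the fermionic Fock space over $L^2(\mathbb{T})=l^2(\mathbb{Z})$. It consists of antisymmetric functions on the
tori $\mathbb{T}^N$, and has the orthonormal basis $c^*_{y_1}\cdots c^*_{y_N}|0\rangle=\det(z_i^{y_j})$, $y_1>\cdots>y_N$.
We denote by $\Pi_N$ the projection onto $N$ particles, and by $M(g)$ the multiplication by $\prod_jg(z_j)$.
Let $p_m:=\sum_jz_j^m$ (so $p_0=N$), $p:=(p_1,p_2,\ldots)$ and $\Delta:=\prod_{i<j}(z_i-z_j)$. For complex sequences we put
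\begin{equation*}
(a|b):=\sum_{m\geq1}\frac{t^m}{m}\bar a_mb_m,\qquad \|a\|_t^2:=(a|a),\qquad
\theta_a:=\im\sum_{m\geq1}\frac{t^m}{m}\bar a_mz^m .
\end{equation*}
Thus $M(e^{i\theta_a})=e^{i\im(a|p)}$.

We use the following standard facts; see \cite[Ch. III]{M}, and \cite[Section 2.1]{D2} for the normalization in (a).
\begin{itemize}
\item[(a)] (Orthogonality.) The map $\U:\F\to\FF$ given by
\begin{equation}\label{U}
\U f:=\Delta f\prod_{i\neq j}(1-tz_i/z_j)^{-1/2}=(1-t)^{N/2}e^{\|p\|_t^2/2}\Delta f
\end{equation}
is unitary. In particular, multiplication by $p_m$ has norm at most $N$ on $\F^N$.
\item[(b)] (Pieri rule.) $H$ is multiplication by $p_1+p_{-1}$. So $\U e^{-iTH}=M(e^{-2iT\cos\xi})\,\U$.
\item[(c)] (Triangularity.) For an interval $I$, the $|\lambda\rangle\in\F_I$ span the symmetric Laurent polynomials
all of whose exponents lie in $I$.
\item[(d)] (Factorization.) The identification $\F_{<x}\otimes\F_{\geq x}=\F$ is given by the associative product
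\begin{equation*}
f\star g:=\sum_{I\sqcup J}f(z_I)\,g(z_J)\prod_{i\in I,\,j\in J}\frac{z_j-tz_i}{z_j-z_i},
\end{equation*}
where the sum runs over the ways of distributing the variables between $f$ and $g$.
\end{itemize}
Fact (d) follows by splitting the sum over $S_N$ into cosets. The product $\star$ is defined for all symmetric Laurent polynomials.
It preserves each $\F_I$, because the last factor stays bounded when a variable tends to $0$ or $\infty$. Moreover,
$p_m(f\star g)=(p_mf)\star g+f\star(p_mg)$.

\begin{lemma}\label{local:lem}
For $m\geq0$ one has $p_m=\sum_xq_m(x)$, where the $q_m(x)$ are translates of one real operator, and $q_m(x)$ acts only on the sites
$[x,x+m]$. It preserves the number $N'$ of particles on these sites and is bounded by $2N'$.
\end{lemma}
\begin{proof}
Take $q_0(x)=n_x$. For $m>0$, let $h(x):=1\otimes p_m$ on $\F_{<x}\otimes\F_{\geq x}$ and $q_m(x):=h(x)-h(x+1)$.
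Let $f,f',g,g'$ be supported in $(-\infty,x)$, $\{x\}$, $(x,x+m]$ and $(x+m,\infty)$, respectively.
Then $q_m(x)$ maps $f\star f'\star g\star g'$ to $f\star((p_mf')\star g)\star g'$.
The middle factor lies in $\F_{[x,x+m]}$ and equals $p_m(f'\star g)-f'\star(p_mg)$.
\end{proof}

\section{Intertwining operators}\label{sec3}

Let $E_a$ be the multiplication by $e^{-\|p-a\|_t^2/2}$ in $\FF$. By (b), the contraction $E_a\U$ intertwines $H$ with
the free fermionic Hamiltonian. For two particles and $a=0$ it amounts to the two-term Chebyshev expansion
in \cite[Section 6]{DE}.

For $y_0\in\mathbb{Z}$ and a real function $\Theta$ on $\mathbb{T}$, let $Q(y_0,\Theta)$ be the orthogonal projection onto the
closed span of the $e^{i\Theta}z^y$ with $y<y_0$. For a projection $Q$, the wedge product is unitary from
$\FF(\operatorname{ran}Q)\otimes\FF(\ker Q)$ onto $\FF$. We regard its inverse as an isometry $D_Q:\FF\to\FF\otimes\FF$. Then
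\begin{equation}\label{move}
D_{Q(y_0,\Theta)}M(e^{-i\phi})=\bigl(M(e^{-i\phi})\otimes M(e^{-i\phi})\bigr)D_{Q(y_0,\Theta+\phi)} .
\end{equation}

\begin{lemma}\label{tria:lem}
The operator $E_a\U$ maps $\F^k_{<x}$ into $\FF(\operatorname{ran}Q(x+k,\theta_a))$, and it maps $\F_{\geq x}$ into
$\FF(\ker Q(x,-\theta_a))$.
\end{lemma}
\begin{proof}
By Eq. \eqref{U}, for fixed particle number $E_a\U f$ is a constant multiple of
\begin{equation*}
e^{\re(a|p)}\Delta f=M(e^{i\theta_a})\,e^{(p|a)}\Delta f=M(e^{-i\theta_a})\,e^{(a|p)}\Delta f .
\end{equation*}
The factor $e^{(p|a)}$ contains only nonpositive powers of the $z_j$, and $e^{(a|p)}$ only nonnegative powers.
By (c), the exponents of $\Delta f$ are smaller than $x+k$ in the first case and at least $x$ in the second.
\end{proof}

Let $\U_I$ be the restriction of $\U$ to $\F_I$. We view $\mathbb{C}^K$ as the space of sequences vanishing beyond index $K$,
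with the Lebesgue measure normalized by $\|\cdot\|_t$. For $k,n\geq0$ and $a,b\in\mathbb{C}^K$ we define a
contraction $W=W_{k,n,a,b}:\FF\to\F_{<x}\otimes\F_{\geq x}$ by
\begin{equation}\label{W}
W:=\Bigl(\U_{<x}^*\Pi_kE_aM(e^{i\theta_b})\otimes\U_{\geq x}^*\Pi_nE_bM(z^{-k}e^{-i\theta_a})\Bigr)D_{Q(x+k,\theta_{a-b})}.
\end{equation}
Let $d_k(a)$ be the $\|\cdot\|_t$-distance from $a$ to the set of sequences bounded by $k$.

\begin{proposition}\label{cut:prp}
Let $N_0,K\geq1$ and $N_0^2t^K\leq1$.
\begin{itemize}
\item[(i)] On the subspace of $\FF$ with at most $N_0$ particles, and with signs depending only on $k$ and $n$,
\begin{equation*}
\Bigl\|\,\U^*-(2\pi^2)^{-K}\sum_{k+n\leq N_0}\pm\iint e^{i\im(a|b)}W_{k,n,a,b}\,\mathrm{d}a\,\mathrm{d}b\,\Bigr\|\leq CN_0^3t^K .
\end{equation*}
\item[(ii)] $\|W\|\leq e^{-(d_k(a)^2+d_n(b)^2)/2}$. Hence $\sum\iint\|W\|\leq(CN_0)^{4K+2}$.
\item[(iii)] If $\chi\in\FF$ is supported where $\|p-\mu\|_t\leq\Lambda$, and if $\|a+b-\mu\|_t\geq2\Lambda$, then
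$\|W\chi\|\leq2^{(k+n)/2}e^{-\Lambda^2/4}\|\chi\|$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $f\in\F^k_{<x}$, $g\in\F^n_{\geq x}$ and $N=k+n$. Write $p'$ and $p''$ for the power sums in the variables of the first and second
tensor factor, and $\wedge$ for the wedge product. We have $\prod_{i\in I,j\in J}(1-tz_i/z_j)=e^{-(p''|p')}$. So (d) and Eq. \eqref{U} give
\begin{equation}\label{wedge}
\U(f\star g)=\pm\wedge\bigl[e^{i\im(p'|p'')}\,\U f\otimes M(z^k)\U g\bigr].
\end{equation}
This identity holds for arbitrary symmetric Laurent polynomials $f$ and $g$.

Observe that $\im\{(p'|b)+(a|p'')-(a|b)\}=\im(p'|p'')-\im(p'-a|p''-b)$. A Gaussian integration therefore yields
\begin{equation}\label{HS}
(2\pi^2)^{-K}\iint E_a(p')E_b(p'')\,e^{i\im\{(p'|b)+(a|p'')-(a|b)\}}\,\mathrm{d}a\,\mathrm{d}b=e^{-\mathcal{R}}\,e^{i\im(p'|p'')},
\end{equation}
where, with $p=p'+p''$,
\begin{equation*}
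\mathcal{R}=\sum_{m>K}\frac{t^m}{m}\Bigl(\tfrac12p_mp_{-m}-(p_m-p''_m)(p_{-m}-p'_{-m})\Bigr).
\end{equation*}
Insert the left-hand side of Eq. \eqref{HS} in Eq. \eqref{wedge} in place of $e^{i\im(p'|p'')}$. Apart from the phase $e^{-i\im(a|b)}$, the integrand is
\begin{equation}\label{integrand}
\wedge\bigl[M(e^{-i\theta_b})E_a\U f\otimes M(z^ke^{i\theta_a})E_b\U g\bigr].
\end{equation}
By Lemma \ref{tria:lem}, the two factors lie in the Fock spaces over the range and the kernel of $Q=Q(x+k,\theta_{a-b})$, respectively.
There $\wedge=D_Q^*$, so the vector \eqref{integrand} equals $W^*(f\otimes g)$.

It remains to estimate the effect of $e^{-\mathcal{R}}$, which we expand in monomials in $p_{\pm m}$, $p'_{-m}$ and $p''_m$ ($m>0$).
The $p_{\pm m}$ commute with $\wedge$. By (c), $p'_{-m}$ preserves $\F_{<x}$ and $p''_m$ preserves $\F_{\geq x}$.
By Eq. \eqref{wedge} and the unitarity of $\U$, a monomial of degree $d$ thus contributes an operator of norm at most $N^d$.
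The error for fixed $(k,n)$ is consequently at most $\exp(CN^2t^K)-1$. Summing over $k$ and taking adjoints proves (i).

Part (ii) holds because $|p_m|\leq k$ in the $k$-particle sector. For (iii), use the form \eqref{integrand} of $W^*$.
The operator $\wedge$ has norm at most $2^{N/2}$ and preserves $p$, while $E_a(p')E_b(p'')\leq e^{-\|p-a-b\|_t^2/4}$.
\end{proof}

\section{The initial state}\label{sec4}

From now on $T$ is large, and
\begin{equation*}
L:=T^{7/4},\qquad \Lambda:=T^{9/10},\qquad r:=e^{-1/L},\qquad R:=t^{-1/4}.
\end{equation*}
Notice that $\sqrt{L}\ll\Lambda\ll T\ll L^{2/3}$. We call a quantity \emph{negligible} if it is $O(e^{-\log^8T})$.
We will replace the homogeneous initial state by
\begin{equation*}
\Psi:=\bigotimes_{x\geq0}|\zeta r^x\rangle\in\F_{\geq0},
\end{equation*}
which is nearly homogeneous on the scale $T$ and has an explicit transform.

\begin{lemma}\label{conc:lem}
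Let $\psi=\bigotimes_x|\zeta_x\rangle$ with $0\leq\zeta_x\leq\zeta$ and $\sum_x\zeta_x^2\leq CL$, and let $\mu_m$ be the expectation of $p_m$ in $\psi$.
The part of $\U\psi$ supported where $|p_0-\mu_0|+\|p-\mu\|_t>\Lambda/2$ has negligible norm.
\end{lemma}
\begin{proof}
Let $X$ be the centered real or imaginary part of $p_m$, and expand $\langle X^{2k}\rangle$ by means of Lemma \ref{local:lem}.
Each term factorizes over clusters of overlapping supports. It vanishes if some cluster is a singleton, so at most $k$ clusters occur.
A cluster of $j$ operators contributes at most $4^j\langle N_I^j\rangle$, where $N_I$ counts the particles in its support, an interval of length
at most $j(m+1)$. Since $\langle n_x^j\rangle\leq\zeta_x^2(Cj)^j$, the sum over all positions of such a cluster is at most $(Cj(m+1))^{Cj}L$.
Hence $\langle X^{2k}\rangle\leq(Ck(m+1))^{Ck}L^k$.

For $k=\lceil\log^9T\rceil$ and $m\leq k$, it follows that $|X|>\Lambda/\log T$ has probability at most $e^{-k}$.
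Outside these events $N\leq CL$, so that the modes $m>k$ contribute $o(1)$ to $\|p-\mu\|_t$.
\end{proof}

Henceforth $\mu$ refers to $\psi=\Psi$. Let $\rho_m(\zeta)$ be the expectation of $q_m(0)$ in $\bigotimes_x|\zeta\rangle$.
It is real and continuous in $\zeta$, and $|\rho_m|\leq2(m+1)\rho_0$. We have $|\mu_m|\leq\mu_0\leq CL$, and by Riemann summation
\begin{equation}\label{sigma}
\frac{\mu_m}{L}\longrightarrow\sigma_m:=\int_0^\zeta\rho_m(\zeta')\frac{\mathrm{d}\zeta'}{\zeta'} .
\end{equation}
Until Section \ref{tba:sec} we \emph{define}
\begin{equation}\label{wdef}
w:=w_0\exp\Bigl(4\sum_{m\in\mathbb{Z}}t^{|m|}\sigma_{|m|}z^m\Bigr),
\end{equation}
and we use $\vartheta$, $f^{\dr}$, $v^{\eff}$ and $\mathcal{S}$ for the quantities built from this even function.
In that section it is shown to solve Eq. \eqref{TBA}.

Let
\begin{equation*}
\Omega:=\sum_{N\geq0}\ \sum_{y_1>\cdots>y_N\geq0}r^{y_1+\cdots+y_N}c^*_{y_1}\cdots c^*_{y_N}|0\rangle .
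\end{equation*}
We call $\kappa\in\FF$ a \emph{pair state} if it is the normalized even or odd part of $M(g)\Omega$ for a function $g$ with the following properties.
The function $\log g$ is holomorphic and bounded by $C\Lambda$ on $|z|\leq R$, and on the unit circle
$G(z):=g(z)g(r^{-2}z^{-1})$ satisfies
\begin{equation}\label{G}
|G|^2=w\tan^2(\xi/2)+o(1),\qquad|\partial_\xi G|\leq C\Lambda .
\end{equation}
Here $w\tan^2(\xi/2)$ is positive and continuous. All error terms below are uniform over the pair states that occur.

\begin{proposition}\label{state:prp}
There is a complex measure $\nu$ of total variation $e^{O(\log^5T)}$, on pairs $(B,\kappa)$ with $\|B-\mu\|_t\leq2\Lambda$ and $\kappa$ a pair state, such that
\begin{equation*}
\Bigl\|\,\U\Psi-\int M(e^{-i\theta_B})\kappa\,\mathrm{d}\nu\,\Bigr\|\leq e^{-c\log^4T}.
\end{equation*}
\end{proposition}

\begin{proof}
The $N$-particle component of $\Psi$ is proportional to $\zeta^N\sum_\lambda P_\lambda(rz)$, with a constant independent of $N$.
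The Littlewood identity \cite[Ch. III.5, Ex. 1]{M} reads
\begin{equation*}
\sum_{\lambda_1\geq\cdots\geq\lambda_N\geq0}P_\lambda(z)=\prod_i\frac1{1-z_i}\prod_{i<j}\frac{1-tz_iz_j}{1-z_iz_j}.
\end{equation*}
Comparing with its case $t=0$, we get $\Delta\sum_\lambda P_\lambda(rz)=r^{-N(N-1)/2}\prod_{i<j}(1-tr^2z_iz_j)\,\Pi_N\Omega$.
By Eq. \eqref{U}, $\U\Psi$ is therefore proportional to $e^{\V(p)}M(g_0)\Omega$, where
\begin{equation*}
\V(p):=\frac{p_0^2}{2L}+\sum_{m\geq1}\frac{t^m}{2m}\bigl(|p_m|^2-r^{2m}p_m^2\bigr),\qquad
g_0(z):=\frac{\zeta\sqrt{r(1-t)}}{\sqrt{1-tr^2z^2}} .
\end{equation*}
Let $K:=\lfloor\log^4T\rfloor$, and let $\V_K$ be the part of $\V$ with $m\leq K$. It is a complex quadratic form on $\mathbb{R}\times\mathbb{C}^K$, and there
\begin{equation*}
(2L)^{-1}(p_0^2+\|p\|_t^2)\leq\re\V_K\leq|\V_K|\leq p_0^2+\|p\|_t^2 .
\end{equation*}
In particular, $Z:=\int e^{-\V_K(B)}\mathrm{d}B$ satisfies $|Z|\geq1$.
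Since $\re(\V-\V_K)\geq0$, the vector $\chi:=e^{\V_K-\V}\U\Psi$ has norm at most $1$, and $\|\chi-\U\Psi\|\leq CL^2t^K$. We write
\begin{equation*}
\chi=Z^{-1}\int_{\mathbb{R}\times\mathbb{C}^K}e^{-\V_K(p-B)}\chi\,\mathrm{d}B ,
\end{equation*}
and note that the integrand has norm at most $1$.

The integral over the $B$ at distance more than $\Lambda$ from $(\mu_0,\ldots,\mu_K)$ multiplies $\chi$ by a function of $p$.
This function is bounded by $(CL)^{K+1}$ everywhere, and by $(CL)^{K+1}e^{-\Lambda^2/16L}$ on the typical set of Lemma \ref{conc:lem}.
So these $B$ may be omitted. The remaining ball has volume $e^{O(\log^5T)}$.

As $\V_K(p)-\V_K(p-B)$ is affine in $p$, the integrand is a multiple of $M(e^{-i\theta_B})M(g)\Omega$ with
\begin{equation*}
\log\frac{g}{g_0}=\frac{B_0}{L}+\sum_{m=1}^K\frac{t^m}{m}(1-r^{2m})(\re B_m)z^m-i\sum_{m=1}^K\frac{t^m}{m}(1+r^{2m})(\im B_m)z^m .
\end{equation*}
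By Eq. \eqref{sigma}, the first two terms together tend to $\sigma_0+2\sum_{m\geq1}t^m\sigma_mz^m$, uniformly on $|z|\leq R$.
The last sum is a polynomial $F$ with real coefficients, and $|F|\leq C\Lambda$ on this disc because $\mu$ is real.
On the unit circle $F(z)+F(r^{-2}z^{-1})$ is real up to $O(\Lambda/L)$. This gives Eq. \eqref{G}.
Finally, we split $M(g)\Omega$ into its even and odd parts.
\end{proof}

\section{Quasi-free states}\label{sec5}

We call a projection $Q=Q(y_0,\Theta)$ \emph{admissible} if $|y_0|\leq CT$ and $\Theta$ extends holomorphically to
$R^{-1}\leq|z|\leq R$ with $|\Theta|\leq CT$. Its \emph{front} is the function $Y:=(y_0+\partial_\xi\Theta)/T$ on $\mathbb{T}$.

We say that a family of states, indexed by $T$, has \emph{rate} $\mathcal{S}'$ if for each fixed $\epsilon>0$ and large $T$ the following holds.
Some subspace of dimension at most $e^{T(\mathcal{S}'+\epsilon)}$ carries weight $1-o(1)$, and every subspace of dimension at most
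$e^{T(\mathcal{S}'-\epsilon)}$ carries weight $o(1)$. The rate is \emph{strong} if both terms $o(1)$ are $O(e^{-cT})$.

\begin{proposition}\label{free:prp}
Let $\kappa$ be a pair state, let $Q_1,Q_2$ be admissible with fronts $Y_1,Y_2$, and let
$\Xi:=(D_{Q_1}\otimes1)D_{Q_2}\kappa\in\FF^{\otimes3}$. The following statements hold uniformly.
\begin{itemize}
\item[(i)] Fix $m\geq0$ and $\epsilon>0$. On the first factor of $D_{Q_2}\kappa$, the probability that
$|p_m/T-\int\vartheta\,(Y_2)_+z^m|>\epsilon$ is $O(e^{-cT})$. The same holds on the first factor of $\Xi$, with $\min(Y_1,Y_2)$ in place of $Y_2$.
\item[(ii)] The reduced state of $\Xi$ on the middle factor has strong rate
\begin{equation*}
\frac12\int|I(\xi)\,\triangle\,I(-\xi)|\ \eta(\vartheta),\qquad I(\xi):=\{y>0\mid Y_1(\xi)<y<Y_2(\xi)\}.
\end{equation*}
\end{itemize}
\end{proposition}

Here $Y_+=\max(Y,0)$, and $|I\triangle I'|$ is the length of the symmetric difference.
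The proof uses the standard description of quasi-free states by their covariance \cite{A}.

\subsection{Covariance of a pair state}
For $f=\sum_yf_yz^y$ put $c(f):=\sum f_yc_y$, $c^*(f):=\sum f_yc_y^*$ and $\bar f:=\sum\bar f_yz^y$.
The even part of $\Omega$ is $\Omega_0=\exp(\sum_{y>y'\geq0}r^{y+y'}c_y^*c_{y'}^*)|0\rangle$, and the odd part is $(\sum_{y\geq0}r^yc_y^*)\Omega_0$.
Hence $\kappa$ is a pure quasi-free vector. This means that
\begin{equation*}
\|(c(f)+c^*(f'))\kappa\|=\|(1-\mathsf{P})(f,f')\|
\end{equation*}
for an orthogonal projection $\mathsf{P}$ in $l^2\oplus l^2$, whose range and kernel are interchanged by $(f,f')\mapsto(\bar f',\bar f)$.

Since $g$ is holomorphic, $c_y\kappa=0$ for $y<0$. For $y\geq0$ the operator
$r^{-y-1}c_{y+1}-r^{-y}c_y-r^yc_y^*-r^{y+1}c^*_{y+1}$ annihilates $\Omega_0$ and anticommutes with $\sum r^yc_y^*$.
We take linear combinations and conjugate by $M(g)$. For every polynomial $u(z)$, the vector $\kappa$ is thus annihilated by
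\begin{equation}\label{ann}
c\bigl((z/r-1)\,u(z)/g(z^{-1})\bigr)-c^*\bigl((1+rz)\,g(z)\,u(r^2z)\bigr).
\end{equation}

Divide $\mathbb{Z}$ into blocks of length $\ell_0:=\lfloor T^{19/20}\rfloor$, one of which starts at $0$. The \emph{wave packets}
\begin{equation*}
\e=\ell_0^{-1/2}\sum_{y_\e\leq y<y_\e+\ell_0}e^{-i\xi_\e y}z^y,\qquad y_\e\in\ell_0\mathbb{Z},\quad\xi_\e\in\tfrac{2\pi}{\ell_0}\mathbb{Z}/2\pi\mathbb{Z},
\end{equation*}
form an orthonormal basis. Fix a window of blocks $|y|\lesssim C_1T$, with $C_1$ large. By \emph{almost all} packets we mean all but $o(T)$ of those in the window.

The Fej\'er kernel $|\e(z)|^2$ has mass $1-o(1)$ on $|\xi-\xi_\e|\leq\ell_0^{-1}\log T$. Since $\Lambda\ll\ell_0/\log T$, we get $G\e=G(\xi_\e)\e+o(1)$.
Likewise, for admissible $Q$, the vector $e^{-i\Theta}\e$ equals $z^{-\lfloor\partial_\xi\Theta(\xi_\e)\rfloor}\e$ up to a phase and an error $o(1)$.
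Therefore
\begin{equation}\label{Qe}
Q\e=\mathbf{1}_{y_\e<TY(\xi_\e)}\,\e+o(1)\qquad\text{for almost all }\e .
\end{equation}

Now let $\ell_0\leq y_\e\leq C_1T$, and take for $u$ in Eq. \eqref{ann} the polynomial part of $g(z^{-1})\e(z)$.
By Cauchy's estimates the omitted coefficients, of $z^{-j}$ say, are $O(e^{C\Lambda}R^{-\ell_0-j})$. They change the two arguments in Eq. \eqref{ann} by $o(1)$.
Also $\e(r^2z)=\e+o(1)$, as $T\ll L$. So
\begin{equation*}
\bigl((e^{i\xi_\e}-1)\,\e,\ -(1+e^{i\xi_\e})G(\xi_\e)\,\e\bigr)
\end{equation*}
lies within $o(1)$ of $\operatorname{ran}\mathsf{P}$, and its norm is bounded below. The same vector formed with $\bar\e$ provides
a second vector in the plane $\mathbb{C}\e\oplus\mathbb{C}\e$, which lies within $o(1)$ of $\ker\mathsf{P}$.
By Eq. \eqref{G} we conclude that, for almost all $\e$,
\begin{equation}\label{Pe}
\begin{minipage}{0.85\textwidth}
$1-\mathsf{P}$ acts on $\mathbb{C}\e\oplus\mathbb{C}\e$, up to $o(1)$, as a rank-one projection of this plane with diagonal
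$(\vartheta_\e,1-\vartheta_\e)$, where $\vartheta_\e:=\vartheta(\xi_\e)\mathbf{1}_{y_\e\geq0}$.
\end{minipage}
\end{equation}
In particular, the one-particle density matrix $\gamma$ of $\kappa$ satisfies $\gamma\e=\vartheta_\e\e+o(1)$.

\subsection{Proof of Proposition \ref{free:prp}}
The vector $\Xi$ is the image of $\kappa$ under the one-particle isometry
$f\mapsto(Q_1Q_2f,\,Vf,\,(1-Q_2)f)$, with $V:=(1-Q_1)Q_2$. So it is quasi-free of definite parity, and its reduced states are quasi-free.
The matrix elements of $e^{\pm i\Theta}$ are bounded by $e^{CT}R^{-|y-y'|}$, and $\gamma$ is supported in $y\geq0$.
If $C_1$ is large, the expected number of particles outside the window is therefore $O(e^{-cT})$
in the first factor of $D_{Q_2}\kappa$ and in the first two factors of $\Xi$.

For (i), the one-particle density matrix $\gamma_1$ of the first factor is $Q_2\gamma Q_2$ or $Q_1Q_2\gamma Q_2Q_1$, respectively, and $\tr\gamma_1\leq CT$.
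We evaluate the mean $\tr(\gamma_1z^m)$ of $p_m$ in the basis of wave packets. By Eqs. \eqref{Qe} and \eqref{Pe} we obtain a Riemann sum for $T$ times the stated integral, up to $o(T)$.

For a bounded real function $F>-1$, Wick's theorem expresses $\langle M(1+F)\rangle$ as a Fredholm Pfaffian:
\begin{equation*}
\langle M(1+F)\rangle^2=e^{2\tr\gamma_1F}\,{\det}_2\bigl(1+\mathsf{K}\,(F\oplus F^{\mathsf{T}})\bigr).
\end{equation*}
The diagonal blocks of $\mathsf{K}$ are $\gamma_1$ and $\gamma_1^{\mathsf{T}}$, and its off-diagonal blocks are the pair correlations, so that $\|\mathsf{K}\|_2^2\leq2\tr\gamma_1$.
Since $|{\det}_2(1+A)|\leq e^{\|A\|_2^2/2}$, we find $\langle M(1+F)\rangle\leq\exp(\tr\gamma_1F+CT\|F\|_\infty^2)$.
Taking $1+F=e^{\delta\cos m\xi}$ and $1+F=e^{\delta\sin m\xi}$, with $|\delta|$ small, proves (i).

For (ii), the covariance $\mathsf{C}$ of the middle factor is given by the quadratic form
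\begin{equation*}
\|(1-\mathsf{P})(\bar V^*f,V^*f')\|^2+\|f'\|^2-\|V^*f'\|^2,
\end{equation*}
where $\bar V$ has the conjugate matrix elements. By Eq. \eqref{Qe}, almost every $\e$ is an approximate eigenvector of $V$ and $V^*$.
The eigenvalue is $1$ if $Y_1(\xi_\e)<y_\e/T<Y_2(\xi_\e)$, and $0$ otherwise. For $\bar V$ the same holds with $-\xi_\e$.
By Eq. \eqref{Pe}, $\mathsf{C}$ thus approximately preserves $\mathbb{C}\e\oplus\mathbb{C}\e$.
If the two eigenvalues agree, then $\mathsf{C}$ is approximately a projection on this plane.
If they differ, it is approximately $\operatorname{diag}(0,1-\vartheta_\e)$ or $\operatorname{diag}(\vartheta_\e,1)$.

The compression $\mathsf{C}_1$ of $\mathsf{C}$ to the window hence differs from this block diagonal matrix by $o(\sqrt T)$ in Hilbert--Schmidt norm.
By the Hoffman--Wielandt inequality and the continuity of $\eta$, the entropy $\frac12\tr\eta(\mathsf{C}_1)$ of the state on the window equals
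$T$ times the stated rate, up to $o(T)$. The eigenvalues of this state are the probabilities of $O(T)$ independent Bernoulli variables.
The logarithm of a single Bernoulli probability has a uniformly bounded exponential moment of order $1/2$.
So Bernstein's inequality gives the strong rate on the window. Outside the window the state is empty with probability $1-O(e^{-cT})$. \qed

\section{Proof of the quasiparticle formula}\label{sec6}

Let $x_1:=\lceil XT\rceil$ and $x_2:=x_1+\ell$, where the constant $X$ is large and in particular exceeds $\max|v^{\eff}|$.
Let $\Psi_T:=e^{-iTH}\Psi$. The interaction is bounded and of nearest-neighbor type, so the Lieb--Robinson bound applies \cite{NS}.
Up to $o(1)$ in trace norm, the state of $[x_1,x_2)$ at time $T$ therefore depends only on the initial state in $[0,CT]$.
On these sites $\Psi$ and $\bigotimes_x|\zeta\rangle$ have overlap $1-O(T^3/L^2)=1-o(1)$.
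Rates are unaffected by such errors. We will show that the reduced state of $\Psi_T$ on $[x_1,x_2)$ has rate $\mathcal{S}$.

\subsection{The first cut}\label{first:sec}
Let $N_<$ be the number of particles to the left of $x_2$. For small $\delta>0$ one has $\|e^{\delta N_<}\Psi\|\leq e^{CT}$.
The operator $e^{\delta N_<}He^{-\delta N_<}-H$ is bounded, as it involves a single bond. Hence $\|e^{\delta N_<}\Psi_T\|\leq e^{CT}$, and
$N_<\leq CT$ in $\Psi_T$ with probability $1-o(1)$. By Lemma \ref{conc:lem} we may also assume that $N\leq CL$.

We now expand $\U^*$ in $\Psi_T=\U^*M(e^{-2iT\cos\xi})\U\Psi$ by Proposition \ref{cut:prp}, with $x=x_2$, $N_0=CL$ and $K=\lfloor\log^2T\rfloor$.
Projecting onto $N_<\leq CT$ deletes the terms with $k>CT$. By Parts (ii) and (iii) of the proposition, Lemma \ref{conc:lem} and $\Lambda^2\gg L$,
we may discard all terms except those with
\begin{equation*}
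d_k(a)\leq\Lambda,\qquad d_n(b)\leq\Lambda,\qquad\|a+b-\mu\|_t\leq2\Lambda .
\end{equation*}
What remains is a superposition of contractions with total variation $e^{O(\log^3T)}$. So we can substitute Proposition \ref{state:prp}
at the cost of an error $o(1)$. By Eqs. \eqref{move} and \eqref{W},
\begin{equation}\label{onecut}
\Psi_T=\int\bigl(\U_{<x_2}^*\Pi_kE_aM(e^{i\phi})\otimes A_3\bigr)D_{Q_2}\kappa\ \mathrm{d}\nu_1+o(1).
\end{equation}
Here $\nu_1$ has total variation $e^{O(\log^5T)}$, the $A_3$ are contractions into $\F_{\geq x_2}$, and
\begin{equation*}
\phi=\theta_{b-B}-2T\cos\xi,\qquad Q_2=Q(x_2+k,\ \theta_{a-b+B}+2T\cos\xi).
\end{equation*}

On the annulus $R^{-1}\leq|z|\leq R$ one has $|\theta_a|\leq C\|a\|_t$. Moreover, $\|a\|_t\leq CT$ and $\|(a-b+B)-2a\|_t\leq4\Lambda$.
So $Q_2$ is admissible, with front
\begin{equation}\label{front}
Y_2=X+\alpha-v+\frac1T\Bigl(k+2\re\sum_{m\geq1}t^m\bar a_mz^m\Bigr)+o(1).
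\end{equation}
Put $a_0:=k$, and fix $m\geq0$ and $\epsilon>0$. Suppose that $|a_m/T-\int\vartheta\,(Y_2)_+z^m|>\epsilon$.
By Proposition \ref{free:prp} (i), the factor $\Pi_kE_a$ then makes the integrand in Eq. \eqref{onecut} exponentially small in $T$.
Such terms may be dropped. Letting $\epsilon$ decrease and the range of $m$ increase slowly with $T$, we keep only terms with
\begin{equation}\label{self}
a_m/T=\int\vartheta\,(Y_2)_+z^m+o(1)\qquad(m\geq0\text{ fixed}).
\end{equation}
The tail of the sum in Eq. \eqref{front} is uniformly small, since $\|a\|_t\leq CT$. Thus
\begin{equation*}
Y_2=X+\alpha-v+\varphi*(\vartheta\,(Y_2)_+)+o(1)
\end{equation*}
in the supremum norm. The right-hand side is a contraction in $Y_2$ by Eq. \eqref{contr}, and its fixed point is the positive function $(X+\alpha)1^{\dr}-v^{\dr}$. Therefore
\begin{equation}\label{Y2}
Y_2=1^{\dr}(X+\alpha-v^{\eff})+o(1).
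\end{equation}

\subsection{The second cut}
The operator $\U^*_{<x_2}$ in Eq. \eqref{onecut} is $\U^*$ followed by the projection onto $\F_{<x_2}$.
We expand this $\U^*$ by Proposition \ref{cut:prp}, with $x=x_1$, $N_0=CT$ and $K=\lfloor\log^6T\rfloor$, and mark the new parameters with primes.
The error is $o(1)$ even after multiplication by the total variation of $\nu_1$. The projection onto $\F_{<x_2}$ acts only on the factor $\F_{\geq x_1}$, and maps it to $\F_{[x_1,x_2)}$.
Because of the factor $E_a$, Parts (ii) and (iii) allow us to keep only the terms with $k'+n'=k$ and
\begin{equation*}
d_{k'}(a')\leq\Lambda,\qquad d_{n'}(b')\leq\Lambda,\qquad\|a'+b'-a\|_t\leq2\Lambda .
\end{equation*}

Next we write $E_a$ as the average of $e^{-i\im(u|a)}M(e^{i\theta_u})$, where the real and imaginary parts of the $u_m$ are independent centered
Gaussians of variance $mt^{-m}$. With probability $1-O(e^{-c\Lambda^2})$ one has $|\theta_u|\leq\Lambda$ on the annulus, and we omit the other $u$.
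By Eq. \eqref{move},
\begin{equation}\label{twocut}
\Psi_T=\int(A_1\otimes A_2\otimes A_3)\,\Xi\ \mathrm{d}\nu_2+o(1),\qquad\Xi=(D_{Q_1}\otimes1)D_{Q_2}\kappa .
\end{equation}
Here $\nu_2$ has total variation $e^{O(\log^7T)}$, the $A_i$ are contractions into $\F_{<x_1}$, $\F_{[x_1,x_2)}$ and $\F_{\geq x_2}$, and
\begin{equation*}
Q_1=Q(x_1+k',\ \theta_{a'-b'-b+B}-\theta_u+2T\cos\xi).
\end{equation*}
Since $\|(a'-b'-b+B)-2a'\|_t\leq6\Lambda$, the projection $Q_1$ is admissible. Its front $Y_1$ is given by Eq. \eqref{front}, with $X$, $k'$, $a'$ in place of $X+\alpha$, $k$, $a$.
The operator $A_1$ contains the factor $\Pi_{k'}E_{a'}$. As before, Proposition \ref{free:prp} (i) lets us keep only terms with
\begin{equation*}
Y_1=X-v+\varphi*\bigl(\vartheta\min(Y_1,Y_2)_+\bigr)+o(1).
\end{equation*}
This is again a contraction. By Eq. \eqref{Y2}, the function $1^{\dr}(X-v^{\eff})$ lies between $0$ and $Y_2$, so it is the fixed point. Hence
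\begin{equation}\label{Y1}
Y_1=1^{\dr}(X-v^{\eff})+o(1).
\end{equation}

\subsection{The entropy}
The functions $\vartheta$ and $1^{\dr}$ are even, while $v^{\eff}$ is odd. By Eqs. \eqref{Y2} and \eqref{Y1},
\begin{equation*}
\tfrac12|I(\xi)\,\triangle\,I(-\xi)|=1^{\dr}\min(2|v^{\eff}|,\alpha)+o(1).
\end{equation*}
By Proposition \ref{free:prp} (ii), all $\Xi$ in Eq. \eqref{twocut} have strong rate $\mathcal{S}$ on the middle factor.
Let $\|\nu_2\|=e^{o(T)}$ denote the total variation, and fix $\epsilon>0$.

Let $\Pi$ be a projection in $\F_{[x_1,x_2)}$ of rank at most $e^{T(\mathcal{S}-\epsilon)}$, and let $\Pi'$ project onto the range of $A_2^*\Pi$.
Then $\Pi A_2=\Pi A_2\Pi'$, so each integrand satisfies
$\|\Pi(A_1\otimes A_2\otimes A_3)\Xi\|\leq\|\Pi'\Xi\|=O(e^{-cT})$. It follows that $\|\Pi\Psi_T\|=o(1)$.

For the opposite bound, each integrand is within $O(e^{-cT})$ of a vector of Schmidt rank at most $e^{T(\mathcal{S}+\epsilon/2)}$
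between the interval and its complement. We use Maurey's sampling argument. Replacing the integral by an average over $\lceil T\|\nu_2\|^2\rceil$ independent samples
produces a mean square error of at most $1/T$. So $\Psi_T$ is within $o(1)$ of a vector of Schmidt rank at most $e^{T(\mathcal{S}+\epsilon)}$.

The state of the interval in the homogeneous chain thus has rate $\mathcal{S}$. Its eigenvalues larger than $e^{-T(\mathcal{S}-\epsilon)}$ have total weight $o(1)$,
which gives $\liminf S(\ell,T)/T\geq\mathcal{S}$. Its largest $e^{T(\mathcal{S}+\epsilon)}$ eigenvalues have weight $1-\delta$ with $\delta=o(1)$.
By translation invariance and conservation of particles, the mean occupation of each site remains $\rho_0$.
The normalized rest of the state thus has at most $\ell\rho_0/\delta$ particles on average, and hence entropy at most $\ell(1+\log(1+\rho_0/\delta))$. Therefore
\begin{equation*}
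S(\ell,T)\leq\log2+T(\mathcal{S}+\epsilon)+\delta\,\ell\bigl(1+\log(1+\rho_0/\delta)\bigr)=T(\mathcal{S}+\epsilon)+o(T).
\end{equation*}
This proves Eq. \eqref{limit} with $w$ given by Eq. \eqref{wdef}.

\subsection{The thermodynamic Bethe Ansatz equation}\label{tba:sec}
We repeat Section \ref{first:sec} without the evolution operator, that is, with $v$ replaced by $0$.
This gives Eq. \eqref{onecut} for $\Psi$ itself. By Eqs. \eqref{self} and \eqref{Y2}, all its terms satisfy $a_m/x_2\to\int\vartheta1^{\dr}z^m$.

Take the inner product with $\Psi=\psi\otimes\psi'$, where $\psi\in\F_{<x_2}$. It shows that $\|\Pi_kE_a\U\psi\|\geq e^{-C\log^5T}$ for at least one term.
The mean of $p_m$ in $\psi$ is $x_2\rho_m+o(T)$. Lemma \ref{conc:lem}, applied to $\psi$, forces $a_m/x_2\to\rho_m$ for such a term. Hence
\begin{equation}\label{rho}
\rho_m=\int\vartheta\,1^{\dr}z^m\qquad(m\geq0).
\end{equation}
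This holds for every $\zeta$. By Eqs. \eqref{sigma} and \eqref{wdef},
\begin{equation*}
\zeta\partial_\zeta\log w=4+4\,\varphi*(\vartheta1^{\dr})=4\cdot1^{\dr},\qquad\text{so}\qquad
\zeta\partial_\zeta\log(1+w)=4\,\vartheta1^{\dr}.
\end{equation*}
For $\xi\neq0$ we have $w\to0$ as $\zeta\to0$. Integrating in $\zeta$ and using Eq. \eqref{rho} gives $\int\log(1+w)z^m=4\sigma_m$.
So Eq. \eqref{wdef} is Eq. \eqref{TBA}.

If $\tilde w$ is a second solution, then $f:=|\log(w/\tilde w)|$ is bounded and satisfies $f\leq\varphi*(\max(\vartheta,\tilde\vartheta)f)$.
Eq. \eqref{contr} holds for $\max(\vartheta,\tilde\vartheta)$ as well, so $f=0$. This completes the proof of Theorem \ref{main:thm}. \qed

\begin{remark}\label{GGE:rem}
By Eq. \eqref{rho}, the Fourier coefficients of $\rho:=\vartheta1^{\dr}$ are the densities of the conserved charges $p_m$ in the initial state.
Moreover, $1^{\dr}=1+\varphi*\rho$. So $\rho$ is the root density of the generalized Gibbs ensemble of the quench, $1^{\dr}$ is its density of states, and
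$1^{\dr}\eta(\vartheta)$ is its Yang--Yang entropy density, as required in \cite{AC1,AC2}.
At $t=0$, Eq. \eqref{TBA} is solved by $w=\rho_0^2\cot^2(\xi/2)$ with $\rho_0=\zeta^2/(1-\zeta^2)$.
For $t>0$ the functions $\vartheta$ and $v^{\eff}$ depend on the two-particle scattering through $\varphi$.
\end{remark}

\begin{remark}
Translation invariance and subadditivity give $S(j\ell,T)\leq jS(\ell,T)$. Take $j\ell/T\to\alpha$ and then $\alpha\to0$.
The analytic function $v^{\dr}$ has only isolated zeros, so for every fixed $\ell$
\begin{equation*}
\liminf_{T\to\infty}\frac{S(\ell,T)}{\ell}\geq\int1^{\dr}\eta(\vartheta).
\end{equation*}
At late times every finite subsystem of the pure state thus carries at least the full Yang--Yang entropy per site.
\end{remark}

\begin{remark}
Proposition \ref{cut:prp} is an operator estimate and does not involve the initial state. The coherent state enters through
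the Littlewood identity, which makes the pair structure explicit. Our approximations are only in norm, so they do not determine the R\'enyi entropies,
for which the quasiparticle picture is expected to fail \cite{BKALC}. The conjecture for the continuous Bose gas and for the XXZ chain is not addressed here.
\end{remark}

\end{document}
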